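\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\def\g{\mathfrak g}\def\m{\mathfrak m}\def\n{\mathfrak n}
\def\aa{\mathfrak a}\def\z{\mathfrak z}\def\q{\mathfrak q}
\def\ll{\mathfrak l}\def\vv{\mathfrak v}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Dc{\mathbb D}
\def\U{\mathcal U}\def\Wc{\mathcal W}\def\Oo{\mathcal O}
\DeclareMathOperator{\WF}{WF}\DeclareMathOperator{\WP}{WP}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[The wave front set of a unitary representation]
{The wave front set of a unitary representation:\\ decay, theta lifts and rigidity}
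\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a real reductive group and $\Pi$ an irreducible unitary
representation of $G$. The exponents of $\Pi$ along a parabolic subgroup are
classically bounded by half the sum of the roots in the nilradical. We prove that
the nilradical may be replaced by the centralizer in it of any point of the wave
front set of the inducing representation. It follows that the wave front set of
$\Pi$ controls the decay of its matrix coefficients. As an application, we obtain
non-vanishing and unitarity of theta lifts far beyond the stable range, under
hypotheses on the wave front set alone. We also prove that the annihilator of
$\Pi$ is a unipotent ideal whenever the centralizer of a generic point of its wave
front set has no abelian or compact quotient.
\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}

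Let $G$ be a real reductive group of inner type \cite{Wa}, not necessarily linear,
with Lie algebra $\g$ and maximal compact subgroup $K$. We identify $\g^*$ with
$\g$ by a non-degenerate invariant symmetric form $B$. Representations are
Casselman--Wallach representations, and an irreducible unitary representation is
identified with its space of smooth vectors. We write $\WF(\Pi)\subseteq\g$ for the
wave front set of the character of $\Pi$ at the identity, with $0$ included. It is
a closed union of nilpotent orbits.

McKee, Pasquale and Przebinda \cite{MPP} compute this set for the theta lifts from
a compact group. For a noncompact group, the results of \cite{L1,P1,P2,He,BMSZ} on
the unitarity and the wave front set of a lift assume either the stable range or a
bound on the growth of the representation at infinity. We shall see that, for a
unitary representation, the growth is itself controlled by the wave front set.

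Let $P=MN$ be a parabolic subgroup and let $\aa$ be the Lie algebra of the split
center of the Levi factor $M$. Let $\aa^+$ be the closed cone on which the roots in
$\n$ are non-negative. For $E\in\m$ let $\n^E$ be the centralizer of $E$ in $\n$,
and set
\[
\rho(H)=\tfrac12\tr(\ad H|_{\n}),\qquad
\rho_E(H)=\tfrac12\tr(\ad H|_{\n^E})\qquad(H\in\aa).
\]
Induction is normalized. Our main result is the following.

\begin{thm}\label{main}
Let $\Pi$ be an irreducible unitary representation of $G$. Suppose that $\Pi$
embeds in $\Ind_P^G(\sigma)$, where $\sigma$ is an irreducible representation of
$M$ on which $\exp\aa$ acts by $e^{-\nu}$. Then
\begin{equation}\label{maineq}
\re\nu(H)\leq\rho_E(H)\qquad(H\in\aa^+,\ E\in\WF(\sigma)).
\end{equation}
\end{thm}

This gives an estimate which involves only $\WF(\Pi)$. Suppose $G$ is semisimple.
Let $\aa_0^+$ and $\rho_0$ be attached to a minimal parabolic subgroup. Let
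$\{H_\alpha\}$ be the basis dual to the simple roots, with the corresponding maximal
parabolic subgroups $M_\alpha N_\alpha$. For a nilpotent element $\xi$ put
\[
r_\alpha(\xi)=\max\{\rho_E(H_\alpha);\ E\in\m_\alpha,\
(E+\n_\alpha)\cap\Ad(G)\xi\neq\emptyset\}.
\]

\begin{corollary}\label{decay}
Let $\Pi$ be irreducible and unitary, and let $\xi\in\WF(\Pi)$. For $K$-finite
vectors $u,u'$ there are constants $C,q$ such that
\[
|\langle\Pi(\exp H)u,u'\rangle|\leq C(1+|H|)^q
\exp\Big(-\rho_0(H)+\sum_\alpha r_\alpha(\xi)\alpha(H)\Big)\qquad(H\in\aa_0^+).
\]
\end{corollary}

For classical groups one number suffices. Let $\Dc=\R$, $\C$ or $\mathbb H$, with
its standard involution, and let $\delta=\dim_\R\Dc$. Let $G$ be the isometry group
of a non-degenerate hermitian or skew-hermitian space $V$ of dimension $d$ over
$\Dc$. An element $H\in\aa_0$ acts by $\pm H_1,\pm H_2,\dots$ on pairs of dual
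isotropic lines. For a representation $\Pi$ of a finite cover of $G$ define
\[
c(\Pi)=\min\{\dim_\Dc\ker\xi;\ \xi\in\WF(\Pi)\}.
\]

\begin{thm}\label{classical}
If $\Pi$ is irreducible and unitary, then there are a continuous seminorm $p$ and a
constant $q$ such that, for all $u,u'\in\Pi$ and $H\in\aa_0^+$,
\[
|\langle\Pi(\exp H)u,u'\rangle|\leq p(u)p(u')(1+|H|)^q
\exp\Big(-\rho_0(H)+\frac{\delta(c(\Pi)+3)}{2}\sum_j|H_j|\Big).
\]
\end{thm}

\begin{remark}
The case $E=0$ of \eqref{maineq} expresses the boundedness of the matrix
coefficients, \cite[Ch.~IV, \S5]{BW}. For generic representations of
$\mathrm{GL}_n$ it gives the bound $\frac12$ familiar from \cite{JS}, as a weak
inequality. Related bounds are known for $p$-adic $\mathrm{GL}_n$ \cite{Be} and for
generic representations of quasi-split classical groups \cite{LMT}. The principle
that larger unitary representations decay faster goes back to Howe's theory of rank
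\cite{H2}. Bounds valid for all non-trivial unitary representations are in
\cite{Oh}.

The representations studied in \cite{MPP} give equality in \eqref{maineq}. Let
$\Pi_n$ be the lift of the trivial representation of the compact group
$\mathrm O_k$ to the metaplectic cover of $\mathrm{Sp}_{2n}(\R)$, with $k<n$. Let
$P$ be the stabilizer of a line. Evaluation at $0$ in a mixed Schr\"odinger model
maps $\Pi_n$ onto $\Pi_{n-1}$, with $\nu=n-\frac k2$. By \cite{MPP},
$\WF(\Pi_{n-1})$ contains an element $E$ of rank $k$, and $\rho_E=n-\frac k2$.
Since $c(\Pi_n)=2n-k$, the number $3$ in Theorem \ref{classical} cannot be replaced
by a negative number.
\end{remark}

Now let $V'$ be a space of the opposite type, of dimension $d'$, with isometry group
$G'$. Then $(G,G')$ is a dual pair acting on $W=\operatorname{Hom}_\Dc(V,V')$, with
the moment maps
\[
\tau(w)=w^*w\in\g,\qquad\tau'(w)=ww^*\in\g'.
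\]
Let $\omega$ be the Weil representation and let $\widetilde G,\widetilde G'$ be the
metaplectic covers. We scale $B$ so that $\omega(Z)$ has the Weyl symbol
$iB(\tau(\cdot),Z)$ for $Z\in\g$, and similarly for $\g'$.

\begin{thm}\label{theta}
Let $\Pi$ be a genuine irreducible unitary representation of $\widetilde G$. Suppose
that
\begin{equation}\label{range}
d'\geq d+c(\Pi)+5
\end{equation}
and that $\tau(w)\in\WF(\Pi)$ for some injective $w\in W$. Then $\Pi$ occurs in
Howe's correspondence, and the corresponding representation $\Pi'$ of
$\widetilde G'$ is unitary. Moreover, $\tau'(w)\in\WF(\Pi')$ for every such $w$.
\end{thm}

Li \cite{L1} proved occurrence and unitarity in the stable range, which requires
$d'\geq2d$. For a representation whose wave front set contains a principal nilpotent
element, \eqref{range} holds once $d'\geq d+7$. The existence of $w$ already forces
$d'\geq d+c(\Pi)$, because $w(\ker\tau(w))$ is the radical of $w(V)$. Thus
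\eqref{range} excludes at most five dimensions. We have not optimized the constants
$3$ and $5$, and we prove only the stated inclusion for $\WF(\Pi')$. See \cite{Zh}
for a survey of the results obtained under growth assumptions.

Our last result concerns all the unitary representations with a given wave front set.
Let $G$ be connected and semisimple, let $E\in\g$ be nilpotent, and let
$\Oo\subseteq\g_\C$ be its complex orbit. The algebra $\C[\Oo]$ has a canonical
filtered quantization $\mathcal A$, with a filtered homomorphism
$\U(\g_\C)\to\mathcal A$ lifting the restriction of polynomials to $\Oo$,
\cite{Lo3,LMM}. Its kernel $I(\Oo)$ is the unipotent ideal attached to $\Oo$.

\begin{thm}\label{rigid}
Suppose that the centralizer $\z$ of $E$ in $\g$ satisfies $\z=[\z,\z]$ and has no
compact simple quotient. Let $\Pi$ be an irreducible unitary representation such that
$\Ad(G)E$ is an orbit of maximal dimension in $\WF(\Pi)$. Then the annihilator of
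$\Pi$ is $I(\Oo)$. In particular, there are only finitely many such $\Pi$.
\end{thm}

For complex simple groups the hypothesis holds for all rigid orbits, apart from six
in the exceptional types, \cite{Ya,dG}. Some hypothesis is needed. For $2\leq k<n$
the lifts from $\mathrm O_k$ to $\mathrm{Sp}_{2n}(\R)$ form an infinite family with
one wave front set \cite{MPP}, and there $\z$ has the quotient $\mathfrak o_k$.
Earlier results in this direction concern representations of low rank \cite{L2},
minimal representations \cite{Sa}, and the complete primality of annihilators for
complex groups \cite{Vo}. The Harish-Chandra modules over $\mathcal A$ are studied
in \cite{LY}.

The proofs use microlocalized vectors, in the spirit of \cite{NV}. The gain of half
an expansion rate in Proposition \ref{dispersion} is analogous to the one for
normally hyperbolic trapping in \cite{NZ}. The operator \eqref{T} imitates the
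Iwahori factorization in the theory of $p$-adic Jacquet modules. Theorem \ref{rigid}
relies in addition on Losev's decomposition of the completed enveloping algebra,
\cite{Lo1,Lo2}.

Theorem \ref{main} is proved in section \ref{secmain}, and Corollary \ref{decay} and
Theorem \ref{classical} in section \ref{secdecay}. Sections \ref{sectheta} and
\ref{secslice} contain the proofs of Theorems \ref{theta} and \ref{rigid}.

\section{\textbf{Wave packets in a representation}}

Let $\sigma$ be a representation of $G$. Realize it as the space of smooth vectors of
a Hilbert representation with norm $\|\cdot\|$, invariant if $\sigma$ is unitary.
Let $\|\cdot\|_j$ be the Sobolev norms.

Below, $t$ runs through a sequence tending to $+\infty$, and $\xi=\xi_t$ is a bounded
sequence in $\g$. We usually suppress the index $t$. Put
\[
D_Z=\sigma(Z)-itB(\xi,Z)\qquad(Z\in\g).
\]
A sequence $v=(v_t)$ is a \emph{packet} with center $\xi$ and width
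$\epsilon\in[0,\frac12)$ if
\[
\|D_{Z_1}\cdots D_{Z_k}v\|=O(t^{k(1/2+\epsilon)})\qquad(k\geq0,\ Z_1,\dots,Z_k\in\g).
\]
By multilinearity the estimate is uniform for bounded $Z_i$. Since
$\sigma(Z)=D_Z+O(t)$, we also have
\begin{equation}\label{sobolev}
\|D_{Z_1}\cdots D_{Z_k}v\|_j=O(t^{j+k(1/2+\epsilon)}).
\end{equation}
For the same reason, $t^{-j}\sigma(u)v$ is a packet when $u\in\U(\g_\C)$ has order at
most $j$. If $g_t$ stays in a compact subset of $G$, then $\sigma(g_t)v$ is a packet
with center $\Ad(g_t)\xi$.

A packet is \emph{visible} if $\|v_t\|\geq t^{-C}$ for some $C$. Let $\WP(\sigma)$ be
the set of $E\in\g$ such that every neighborhood of $E$ contains the center of a
visible packet of width $0$. This set is closed. It does not change when $\sigma$ is
twisted by a character. The following comparison is proved in Appendix \ref{appWF}.

\begin{lemma}\label{compare}
We have $\WF(\sigma)\subseteq\WP(\sigma)$, with equality if $\sigma$ is irreducible
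and unitary.
\end{lemma}

Let $\kappa$ be a diffeomorphism from a neighborhood of $0$ in $\g$ onto a
neighborhood of $1$ in $G$, with $\kappa(0)=1$ and $d\kappa_0=\mathrm{id}$. Put
$s=t^{1/2+\epsilon}$. For a bounded sequence $\phi$ in $C_c^\infty(\g)$ define
\begin{equation}\label{cutoff}
T(\phi)=\int_\g\phi(Z)e^{-itB(\xi,Z)/s}\sigma(\kappa(Z/s))\,dZ.
\end{equation}
These operators are uniformly bounded. If $\sigma$ is unitary, then $T(\phi)^*$ has
the same form, with the chart $\kappa(-Z)^{-1}$.

\begin{lemma}\label{create}
For $Y\in\g$ we have $D_YT(\phi)=sT(\phi')$, where $\phi'$ is bounded in
$C_c^\infty(\g)$. Hence $T(\phi)$ maps bounded sequences in the Hilbert space to
packets of width $\epsilon$. The same holds if $\kappa$ varies in a compact smooth
family.
\end{lemma}

\begin{proof}
Let $Y^\sharp$ be the right invariant vector field defined by $Y$, written in the
chart $\kappa$. Then $Y^\sharp(0)=Y$. Integration by parts gives
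\[
\phi'=-\operatorname{div}\big(\phi\,Y^\sharp(Z/s)\big)
+i\frac ts\,B\big(\xi,Y^\sharp(Z/s)-Y\big)\phi.
\]
On compact sets $Y^\sharp(Z/s)-Y$ and all its derivatives are $O(s^{-1})$, and
$t\leq s^2$.
\end{proof}

For a subspace $\ll\subseteq\g$ and an integer $L\geq1$, choose a real even function
$\phi\in C_c^\infty(\ll)$ with integral $1$ whose moments of orders $1,\dots,L-1$
vanish. Set
\[
T_\ll=\int_\ll\phi(Z)e^{-itB(\xi,Z)/s}\sigma(\exp(Z/s))\,dZ.
\]
This operator is uniformly bounded in each Sobolev norm, and it is self-adjoint if
$\sigma$ is unitary. Taylor's formula for the one-parameter group generated by $D_Z$
shows that
\begin{equation}\label{taylor}
\|T_\ll x-x\|_j\leq Cs^{-L}\sup_{Z\in\ll,\ |Z|\leq1}\|D_Z^Lx\|_j\qquad(x\in\sigma).
\end{equation}

\begin{lemma}\label{symbol}
Let $u\in\U(\g_\C)$ annihilate $\sigma$, and let $f$ be its principal symbol, viewed
as a polynomial on $\g$. If $\xi$ is the center of a visible packet $v$ of width $0$,
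then $f(\xi)=O(t^{-1/4})$.
\end{lemma}

\begin{proof}
Let $j$ be the order of $u$. Then $0=(it)^{-j}\sigma(u)=f(\xi)+r$. Here $r$ is a
combination, with bounded coefficients, of non-empty products of the operators
$t^{-1}D_Z$ and $t^{-1}$. Hence $f(\xi)^kv=(-r)^kv=O(t^{-k/2})$. Take $k$ large.
\end{proof}

\section{\textbf{Dispersion along a split torus}}

Let $\Pi$ be unitary, let $P=MN$ be a parabolic subgroup, and let $\bar\n$ be the
opposite nilradical. Fix $E\in\m$ and $H\in\aa^+$. We scale $H$ so that the
eigenvalues of $\ad H$ lie in $[-\frac14,\frac14]$, and we write
$t^{-H}=\exp(-(\log t)H)$.

\begin{proposition}\label{dispersion}
There is a neighborhood $\Omega$ of $E$ in $\m$ with the following property. If
$0<\epsilon<\frac14$, and $u,u'$ are packets of width $\epsilon$ with a common center
in $\Omega$, then
\[
\langle\Pi(t^{-H})u,u'\rangle=O\big(t^{-\rho(H)+\rho_E(H)+2\epsilon\dim\n}\big).
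\]
\end{proposition}

\begin{proof}
The pairing $B(E,[Y,X])$ between $\bar\n$ and $\n$ is invariant under $\exp\aa$. Its
kernel in $\n$ is $\n^E$. Let $\ll$ be an $\ad H$-stable complement of $\n^E$ in
$\n$, with eigenvalues $\lambda_1,\dots,\lambda_r\in[0,\frac14]$. Thus
\[
\lambda_1+\dots+\lambda_r=2\rho(H)-2\rho_E(H).
\]
There are $Y_j\in\bar\n$, with $[H,Y_j]=-\lambda_jY_j$, whose span is paired
perfectly with $\ll$. Choose a compact neighborhood $\Omega$ so that, for every
$\xi\in\Omega$, the linear forms
\[
x_j(X)=B(\xi,[Y_j,X])\qquad(1\leq j\leq r)
\]
are coordinates on $\ll$.

For $X\in\ll$ with $|X|\leq t^{-1/2}$, put $v_X=\Pi(\exp X)\Pi(t^{-H})u$ and
$Z_j=\Ad(t^H)\Ad(\exp(-X))Y_j$. Then
\[
Z_j=t^{-\lambda_j}Y_j+O(t^{1/4}|X|)=O(t^{-\lambda_j}).
\]
Since $t^H$ fixes $\xi$ and $B(\xi,Y_j)=0$, we also have
$B(\xi,Z_j)=x_j(X)+O(t^{-1})$. Therefore $\Pi(Z_j)-itx_j(X)$ differs from $D_{Z_j}$
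by a bounded scalar. By unitarity,
\begin{equation}\label{frequency}
\|(\Pi(Y_j)-itx_j(X))^kv_X\|=\|(\Pi(Z_j)-itx_j(X))^ku\|
=O(t^{k(1/2+\epsilon-\lambda_j)}).
\end{equation}

Take two such elements $X,X'$. Write $itx_j(X-X')$ as the difference of the commuting
skew-symmetric operators $\Pi(Y_j)-itx_j(X')$ and $\Pi(Y_j)-itx_j(X)$. The binomial
formula and \eqref{frequency} give
\[
|tx_j(X-X')|^k\,|\langle v_X,v_{X'}\rangle|=O(t^{k(1/2+\epsilon-\lambda_j)}).
\]
This holds for all $j$ and $k$. Hence
\begin{equation}\label{orthogonal}
|\langle v_X,v_{X'}\rangle|\leq
C\prod_{j=1}^r\big(1+t^{1/2-\epsilon+\lambda_j}|x_j(X-X')|\big)^{-2}.
\end{equation}

Form $T_\ll$ with $s=t^{1/2+2\epsilon}$. Since $B(\xi,\ll)=0$,
\[
T_\ll\Pi(t^{-H})u=\int_\ll s^r\phi(sX)v_X\,dX.
\]
Integrating \eqref{orthogonal}, we obtain
\[
\|T_\ll\Pi(t^{-H})u\|^2\leq Cs^r\prod_{j=1}^rt^{-1/2+\epsilon-\lambda_j}
=Ct^{3r\epsilon-2\rho(H)+2\rho_E(H)}.
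\]
By \eqref{taylor}, $T_\ll u'=u'+O(t^{-L\epsilon})$. Since $T_\ll$ is self-adjoint,
the proposition follows when $L$ is large.
\end{proof}

\section{\textbf{Proof of the main theorem}}\label{secmain}

By Lemma \ref{compare}, Theorem \ref{main} is a consequence of the next statement.

\begin{proposition}\label{mainWP}
In the situation of Theorem \ref{main}, the inequality \eqref{maineq} holds for all
$E\in\WP(\sigma)$.
\end{proposition}

Let $\sigma_1=\sigma\otimes|\det\Ad|_\n|^{1/2}$. Evaluation at the identity gives a
non-zero continuous map $J:\Pi\to\sigma_1$ such that, for some $k$,
\begin{equation}\label{J}
J\Pi(mn)=\sigma_1(m)J\quad(m\in M,\ n\in N),\qquad\|Jv\|\leq C\|v\|_k.
\end{equation}
In particular,
\begin{equation}\label{JA}
J\Pi(t^{-H})=t^{(\nu-\rho)(H)}J\qquad(H\in\aa).
\end{equation}
The image of $J$ is stable under the Schwartz algebra of $M$. By the
Casselman--Wallach theorem, $\sigma_1$ is an algebraically simple module over this
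algebra, \cite[\S11.8]{Wa}. Hence $J$ is onto, and therefore open.

Fix $E\in\WP(\sigma)$, and let $H$ and $\Omega$ be as in Proposition
\ref{dispersion}. Choose a packet $w$ in $\sigma_1$, of width $0$, with center $\xi$
in $\Omega$ and $\|w\|\geq t^{-C_0}$. The sequences $t$ and $\xi$ remain fixed in
this section. For $0<\epsilon<\frac14$ define
\[
\gamma(\epsilon)=\sup_u\ \limsup_{t\to\infty}\frac{\log\|Ju_t\|}{\log t},
\]
where $u$ runs through the packets in $\Pi$ with center $\xi$ and width $\epsilon$.
We shall use the operator
\begin{equation}\label{T}
T=T_\n T_\m T_{\bar\n},\qquad s=t^{1/2+\epsilon}.
\end{equation}
It has the form \eqref{cutoff} for the chart $X+Z+Y\mapsto\exp X\exp Z\exp Y$ on
$\n\oplus\m\oplus\bar\n$. By \eqref{J}, $JT_\n=J$ and $JT_\m=T_\m J$.

\begin{lemma}\label{finite}
The function $\gamma(\epsilon)$ has a finite limit as $\epsilon\to0+$.
\end{lemma}

\begin{proof}
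The function is non-decreasing, and $\gamma\leq k$ by \eqref{sobolev}. We need a
lower bound independent of $\epsilon$.

Since $J$ is open, \eqref{sobolev} provides vectors $v_t\in\Pi$ with $Jv=w$ and
$\|v\|_{k+1}=O(t^{C_1})$. Choose $H_0\in\aa$ on which all the roots in $\n$ are
positive and exceed $C_0+C_1+1$. Put $b=t^{-H_0}$. Then
\[
\Pi(b)^{-1}T_{\bar\n}\Pi(b)v
=\int_{\bar\n}\phi(Y)\Pi\big(\exp(\Ad(b^{-1})Y/s)\big)v\,dY=v+O(t^{-C_0-1})
\]
in the norm $\|\cdot\|_k$. If $L$ is large, \eqref{taylor} gives
$T_\m w=w+O(t^{-C_0-1})$. Hence, by \eqref{JA},
\[
JT\Pi(b)v=t^{(\nu-\rho)(H_0)}\big(w+O(t^{-C_0-1})\big).
\]
By unitarity and Lemma \ref{create}, $t^{-C_1}T\Pi(b)v$ is a packet of width
$\epsilon$. Thus $\gamma(\epsilon)\geq\re(\nu-\rho)(H_0)-C_0-C_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainWP}]
Let $u$ be a packet of width $\epsilon/2$. Put
\[
x=\Pi(t^{-H})u,\qquad\beta=\rho(H)-\rho_E(H)-2\epsilon\dim\n.
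\]

First we show that $T$ has almost no effect on $Jx$. We have
$D_Z\Pi(t^{-H})=\Pi(t^{-H})D_{\Ad(t^H)Z}$, and $\Ad(t^H)$ is bounded on $\m+\bar\n$.
The operator $\Pi(t^{-H})$ has norm $O(t^{k/4})$ with respect to $\|\cdot\|_k$. Hence
\[
\|D_Z^Lx\|_k=O(t^{2k+L(1+\epsilon)/2})\qquad(Z\in\m+\bar\n,\ |Z|\leq1).
\]
Applying \eqref{taylor} to $T_{\bar\n}$ and $T_\m$, and then \eqref{JA}, we get
\begin{equation}\label{step}
JTx=t^{(\nu-\rho)(H)}Ju+O(t^{2k-L\epsilon/2}).
\end{equation}

Next we show that $t^\beta Tx$ is a packet of width $\epsilon$. By Lemma
\ref{create}, $D_{Z_1}\cdots D_{Z_j}T=s^jT'$, with $T'$ of the form \eqref{cutoff}.
For any sequence $y$ of unit vectors, $T'^*y$ is a packet of width $\epsilon$. So
Proposition \ref{dispersion} gives $\langle T'x,y\rangle=O(t^{-\beta})$. Hence
$\|T'x\|=O(t^{-\beta})$, as required.

It follows that $\|JTx\|\leq t^{\gamma(\epsilon)-\beta+o(1)}$. We take $L$ large in
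\eqref{step} and pass to the supremum over $u$. The result is
\[
\re\nu(H)\leq\rho_E(H)+2\epsilon\dim\n+\gamma(\epsilon)-\gamma(\epsilon/2).
\]
Now let $\epsilon\to0+$ and use Lemma \ref{finite}.
\end{proof}

\section{\textbf{The decay of matrix coefficients}}\label{secdecay}

The next lemma is a version for packets of the familiar description of the wave front
set of an induced representation, \cite{BV}.

\begin{lemma}\label{induced}
If $\Pi$ embeds in $\Ind_P^G(\sigma)$, then
$\WF(\Pi)\subseteq\Ad(K)(\WP(\sigma)+\n)$.
\end{lemma}

\begin{proof}
The set on the right is closed. By Lemma \ref{compare}, it suffices to show that it
contains a limit point of the center $\xi$ of any visible packet $v$ of width $0$.

The embedding is topological, by the Casselman--Wallach theorem. Thus there is a
finite set $S\subseteq\U(\g_\C)$ such that
\[
\|v\|\leq C\max_{u\in S,\ g\in K}\|J\Pi(g)\Pi(u)v\|.
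\]
After passing to a subsequence, we obtain a packet $v'=t^{-j}\Pi(g_t)\Pi(u)v$ with
$\|Jv'\|\geq t^{-C}$, such that both $g_t\in K$ and $\xi$ converge. Its center is
$\xi'=\Ad(g_t)\xi$. For $X\in\n$ and every $L$,
\[
(-itB(\xi',X))^LJv'=JD_X^Lv'=O(t^{k+L/2}).
\]
Hence $B(\xi',X)\to0$, so that $\lim\xi'\in\m+\n$. Moreover, $t^{-k}Jv'$ is a visible
packet of width $0$ in $\sigma_1$, centered at the $\m$-component of $\xi'$. The
limit of that component therefore belongs to $\WP(\sigma)$.
\end{proof}

Suppose that $\Pi$ embeds in a representation induced from a parabolic subgroup
contained in $P$. Induction in stages and Frobenius reciprocity show that $\Pi$
embeds in $\Ind_P^G(\sigma)$ for some irreducible $\sigma$ on which $\exp\aa$ acts by
the same character. We use this in both proofs below.

\begin{proof}[Proof of Corollary \ref{decay}]
Consider the finitely many $\mu$ such that $\Pi$ embeds in a minimal principal series
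with the character $e^{-\mu}$ of $\exp\aa_0$. By Casselman's theory of leading
exponents, \cite[\S\S4.2, 4.3]{Wa}, the estimate holds with
$\max_\mu\re\mu(H_\alpha)$ in place of $r_\alpha(\xi)$. Given $\mu$ and $\alpha$,
choose $\sigma$ for $M_\alpha N_\alpha$ as above. By Lemma \ref{induced} there is
$E\in\WP(\sigma)$ such that $E+\n_\alpha$ meets the orbit of $\xi$. Proposition
\ref{mainWP} gives $\re\mu(H_\alpha)\leq\rho_E(H_\alpha)\leq r_\alpha(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
Put $c=c(\Pi)$. The restriction of $\Pi$ to the identity component is a finite sum of
mutually conjugate irreducible representations. The wave front set of each of them
contains an element $\xi$ with $\dim_\Dc\ker\xi=c$. So we may assume that the group
is connected and that $\WF(\Pi)$ contains such a $\xi$.

By the Langlands classification, \cite[Ch.~5]{Wa}, $\Pi$ embeds in
$\Ind_{P_1}^G(\sigma_0\otimes e^{-\Lambda})$. Here $\sigma_0$ is unitary and square
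integrable modulo the center, and $\Lambda$ is real and dominant for $P_1$. Since
$\Pi$ is unitary, $\Lambda$ vanishes on the center of $\g$. Let $\Lambda_1$ be the
largest absolute value of a coordinate of $\Lambda$. The smooth matrix coefficients
of the induced representation are dominated, up to continuous seminorms, by the
spherical function with parameter $-\Lambda$; see \cite[Chs.~4 and 5]{Wa} and
\cite{CHH}. The standard bound for that function gives the desired estimate with
$\Lambda_1$ in place of $\delta(c+3)/2$. It remains to bound $\Lambda_1$, and we may
assume that $\Lambda\neq0$.

The group $P_1$ is the stabilizer of a flag of isotropic subspaces, and $\Lambda_1$
is the coordinate of $\Lambda$ on the first member $X$ of this flag. Let
$l=\dim_\Dc X$. The existence of $\sigma_0$ forces $l=1$, or $l=2$ and $\Dc=\R$.
Write $V=X\oplus V_0\oplus X^*$, and let $P\supseteq P_1$ be the stabilizer of $X$.
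Let $H\in\aa^+$ act by $1,0,-1$ on the three summands. Then $\Pi$ embeds in some
$\Ind_P^G(\sigma)$ with $\re\nu(H)=l\Lambda_1$.

By Lemma \ref{induced}, a conjugate of $\xi$ lies in $E+\n$ for some
$E\in\WP(\sigma)$. Let $E_1$ and $E_0$ be the nilpotent operators induced by $E$ on
$X$ and $V_0$. Then $E_0$ is a subquotient of that conjugate of $\xi$. The number of
Jordan blocks cannot increase in a subquotient. Hence $\dim_\Dc\ker E_0\leq c$.

The eigenspaces of $\ad H$ in $\n$ are $\n_1=\operatorname{Hom}_\Dc(V_0,X)$ and
$\n_2\subseteq\operatorname{Hom}_\Dc(X^*,X)$, with eigenvalues $1$ and $2$. The space
$\n_1^E$ consists of the maps $f$ with $E_1f=fE_0$. Filtering $X$ by an $E_1$-stable
complete flag, we see that $\dim_\R\n_1^E\leq\delta lc$. Also,
$\dim_\R\n_2\leq\delta$ if $l=1$, and $\dim_\R\n_2\leq3$ if $l=2$. By Proposition
\ref{mainWP},
\[
l\Lambda_1\leq\tfrac12\delta lc+\dim_\R\n_2\leq\tfrac12\delta l(c+3).\qedhere
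\]
\end{proof}

\section{\textbf{The unitarity and the wave front set of $\Pi'$}}\label{sectheta}

We keep the assumptions of Theorem \ref{theta} and let $\omega$ act on its smooth
vectors. Following \cite{L1}, consider the hermitian form
\begin{equation}\label{form}
(\varphi\otimes\bar u,\varphi'\otimes\bar u')
=\int_G\langle\omega(g)\varphi,\varphi'\rangle\,
\overline{\langle\Pi(g)u,u'\rangle}\,dg
\end{equation}
on $\omega\otimes\overline\Pi$. The integrand does not depend on the lift of $g$ to
$\widetilde G$. The splitting used in the next proof comes from \cite{He}.

\begin{lemma}\label{positive}
The integral \eqref{form} converges absolutely and defines a continuous positive
semidefinite form.
\end{lemma}

\begin{proof}
In a Schr\"odinger model in which $\exp\aa_0$ acts by dilations, one sees that
\begin{equation}\label{weil}
|\langle\omega(\exp H)\varphi,\varphi'\rangle|\leq
p(\varphi)p(\varphi')\exp\Big(-\frac{\delta d'}2\sum_j|H_j|\Big)
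\end{equation}
for some continuous seminorm $p$. The density of the Haar measure on $\aa_0^+$ is
$O(e^{2\rho_0(H)})$. Moreover, $2\rho_0(H)\leq\delta d\sum_j|H_j|$, and $d$ may be
replaced here by $d-2$ if $G$ is orthogonal.

Choose an orthogonal decomposition $V'=V_1'\oplus V_2'$ with $\dim V_1'=d+1$. If $G$
is orthogonal, so that $V'$ is symplectic, let $\dim V_1'$ instead be the even one of
$d$ and $d+1$. By \eqref{range}, $\dim V_2'\geq c(\Pi)+4$. On a finite cover of $G$ we
have $\omega=\omega_1\widehat\otimes\,\omega_2$. By \eqref{weil} and Theorem
\ref{classical}, the smooth matrix coefficients of $\omega_1$ and of
$\omega_2\otimes\overline\Pi$ are square integrable. Their $L^2$-norms are bounded by
continuous seminorms. This proves convergence and continuity.

Let $x=\sum_i\varphi_i\otimes\eta_i$, with $\varphi_i\in\omega_1$ and
$\eta_i\in\omega_2\otimes\overline\Pi$. Then $(x,x)$ is the $L^2$ scalar product of
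the matrix valued functions $\big(\langle g\varphi_i,\varphi_j\rangle\big)$ and
$\big(\overline{\langle g\eta_i,\eta_j\rangle}\big)$. Both are positive definite and
square integrable. Hence their Fourier transforms are positive operators almost
everywhere, and $(x,x)\geq0$ by the Plancherel theorem. Such vectors $x$ are dense.
\end{proof}

Let $\varphi_0\in\omega$ be a normalized Gaussian, and let $\varphi_z$ be its
translate by $z\in W$ under the Heisenberg group. Gaussian integration,
\cite[Ch.~4]{Fo}, gives
\[
\langle\omega(g)\varphi_z,\varphi_z\rangle
=\langle\omega(g)\varphi_0,\varphi_0\rangle\,e^{\Phi(g,z)},
\]
where $\Phi$ is smooth in $g$ and quadratic in $z$. For a suitable Euclidean norm on
$W$,
\begin{align}
\re\Phi(g,z)&=-\min_{y\in W}\big(|y-z|^2+|g.y-z|^2\big),\label{realpart}\\
\Phi(\exp Z,z)&=iB(\tau(z),Z)+O(|Z|^2|z|^2).\label{phase}
\end{align}

\begin{proof}[Proof of Theorem \ref{theta}]
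Let $w_0$ be injective, with $\tau(w_0)\in\WF(\Pi)$. Choose $b\in C_c^\infty(W)$,
$b\geq0$, with $b(w_0)>0$ and with arbitrarily small support consisting of injective
maps. The map $\tau$ is a submersion at such points. So the image of the measure
$b(w)\,dw$ under $\tau$ has a smooth density $f$, which is positive near $\tau(w_0)$.

By Lemma \ref{compare} there is a visible packet $u$ of width $0$ in $\Pi$ whose
center converges to a point $\xi_\infty$ with $f(\xi_\infty)>0$. Since $D_Z$ is
skew-symmetric, $\|D_Zu\|\leq\|u\|^{1-1/k}\|D_Z^ku\|^{1/k}$. For large $k$ this gives
$\|D_Zu\|=O(t^{3/4})\|u\|$. Therefore
\begin{equation}\label{limit}
\|u\|^{-2}\langle\Pi(\exp(Z/t))u,u\rangle\longrightarrow e^{iB(\xi_\infty,Z)}
\qquad(Z\in\g).
\end{equation}

Put $x_{t,w}=\varphi_{\sqrt t\,w}\otimes\bar u_t$ and
$F_t(g)=\int_Wb(w)e^{t\Phi(g,w)}\,dw$. Then
\begin{equation}\label{average}
\int_Wb(w)(x_{t,w},x_{t,w})\,dw=\int_GF_t(g)\,
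\langle\omega(g)\varphi_0,\varphi_0\rangle\,\overline{\langle\Pi(g)u,u\rangle}\,dg.
\end{equation}
If both $y$ and $yg^{-1}$ are close to an injective $w$, then $g$ is close to $1$. So
\eqref{realpart} shows that $F_t$ decays exponentially in $t$, uniformly outside any
neighborhood of $1$. By \eqref{sobolev} and the estimates in Lemma \ref{positive},
that part of $G$ contributes an exponentially small amount to \eqref{average}.

For small $Z$, \eqref{phase} and the submersivity of $\tau$ give
$|d_w\Phi(\exp Z,w)|\geq C^{-1}|Z|$ on the support of $b$. All the $w$-derivatives of
$\Phi(\exp Z,w)$ are $O(|Z|)$, and $\re\Phi\leq0$. Integration by parts yields
$F_t(\exp Z)=O((1+t|Z|)^{-k})$ for every $k$.

We now substitute $Z/t$ for $Z$. By \eqref{phase}, \eqref{limit} and dominated
convergence, the product of \eqref{average} with $t^{\dim\g}\|u\|^{-2}$ tends to a
positive multiple of
\[
\int_\g\Big(\int_Wb(w)e^{iB(\tau(w)-\xi_\infty,Z)}\,dw\Big)dZ.
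\]
This is a positive multiple of $f(\xi_\infty)$. Hence there are $w_t$ in the support
of $b$ and a constant $C$ such that, for large $t$,
\begin{equation}\label{nonzero}
(x_{t,w_t},x_{t,w_t})\geq t^{-C}.
\end{equation}

In particular, the form \eqref{form} is not zero. Restrict it to the tensor product
of the Fock model and the Harish-Chandra module of $\overline\Pi$, and divide by the
radical. We obtain a non-zero unitarizable quotient of the full theta lift of $\Pi$.
By Howe's theorem \cite{H3}, the full lift has finite length and a unique irreducible
quotient. So our quotient is the Harish-Chandra module of $\Pi'$, and $\Pi'$ is
unitary.

Finally, let $D'_Z=\omega(Z)-itB(\tau'(w_t),Z)$ for $Z\in\g'$, and let
$z=\sqrt t\,w_t$. Conjugation by the Heisenberg translation by $z$ turns $D'_Z$ into
$\omega(Z)$ plus an operator with a linear symbol of size $O(t^{1/2})$. So
$D'_{Z_1}\cdots D'_{Z_k}\varphi_z$ is $O(t^{C+k/2})$ in any fixed Schwartz seminorm,
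with $C$ independent of $k$. By the continuity of the form, there is $C$ such that
the image of $t^{-C}x_{t,w_t}$ in $\Pi'$ is a packet of width $0$ with center
$\tau'(w_t)$. It is visible by \eqref{nonzero}. Shrinking the support of $b$, we get
$\tau'(w_0)\in\WP(\Pi')=\WF(\Pi')$.
\end{proof}

\section{\textbf{The slice through a generic point of the wave front set}}
\label{secslice}

In this section we prove Theorem \ref{rigid}. Let $I$ be the annihilator of $\Pi$. By
\cite[Theorem 4.1]{BV} and Lemmas \ref{compare} and \ref{symbol}, the associated
variety of $I$ contains $\WF(\Pi)$ and has the same dimension. It is a finite union
of orbits, so it coincides with $\Oo$ near $E$.

Complete $E$ to an $\mathfrak{sl}_2$-triple $(E,h,F)$. Let $\q$ be the centralizer of
the triple, and $Q$ the corresponding connected group. Put $\vv=[F,\g]$, so that
$\g=\vv\oplus\z$ and the form $B(E,[\cdot,\cdot])$ is non-degenerate on $\vv$. The
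algebra $\q$ is a reductive Levi factor of $\z$. Our hypothesis has two consequences.
First, $\q$ is semisimple without compact factors. Second, $\q$ generates $\z$ as an
ideal, because the quotient by that ideal is both nilpotent and perfect.

\subsection{\textbf{The completed enveloping algebra}}
Let $R\subseteq\U(\g_\C)[\hbar]$ be the algebra generated by $\hbar$ and the elements
$x_Z=-i\hbar Z$, $Z\in\g$. It has an antilinear anti-involution $*$ fixing these
generators. The bracket $\{a,b\}=\frac i\hbar[a,b]$ satisfies
$\{x_Z,x_{Z'}\}=x_{[Z,Z']}$.

Give order $1$ to the elements $x_Z-B(E,Z)$ and order $2$ to $\hbar$. Let
$\mathcal F^k$ be the resulting decreasing filtration, and $\widehat R$ the
completion. We also grade $R$: the degree of $\hbar$ is $2$, and that of $x_Z$ is
$j+2$ if $[h,Z]=jZ$. The filtration is compatible with the grading, with $*$ and with
the action of $Q$.

The next lemma is Losev's decomposition theorem \cite{Lo1,Lo2}, with the involution
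taken into account. A proof is given in Appendix \ref{appDarboux}.

\begin{lemma}\label{darboux}
There is a $Q$-equivariant linear map $\vv\ni Z\mapsto y_Z\in\widehat R$, preserving
the degrees of the $x_Z$, such that
\[
y_Z^*=y_Z,\qquad y_Z\equiv x_Z-B(E,Z)\bmod\mathcal F^2,\qquad
\{y_Z,y_{Z'}\}=B(E,[Z,Z']).
\]
Let $\widehat\Wc$ be the centralizer of the $y_Z$, and let $\Wc$ be the span of its
homogeneous elements. Then:
\begin{enumerate}
\item[(a)] Every element of $\widehat R$ is uniquely a series $\sum y^\alpha a_\alpha$,
where $a_\alpha\in\widehat\Wc$ and the $y^\alpha$ are ordered monomials. A closed
ideal stable under all the $\{y_Z,\cdot\}$ contains the coefficients of its elements.
\item[(b)] $\Wc$ is dense in $\widehat\Wc$, and $\Wc/\hbar\Wc$ is a polynomial algebra
on generators of positive degrees. Its cotangent space at the origin is $\z_\C$, and
the Poisson bracket induces the Lie bracket on it.
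\end{enumerate}
\end{lemma}

Call a graded ideal of $\Wc$ \emph{saturated} if the quotient has no $\hbar$-torsion.

\begin{lemma}\label{unique}
There is at most one proper saturated ideal of $\Wc$ containing $\q\cdot\Wc$.
\end{lemma}

\begin{proof}
Let $\mathcal N_0$ be the smallest saturated ideal containing $\q\cdot\Wc$, and
suppose that it is proper. Its image in $\Wc/\hbar\Wc$ is a graded Poisson ideal. The
differentials at the origin of its elements form an ideal of $\z_\C$ containing
$[\q,\z]\supseteq\q$. So they fill $\z_\C$. By the graded Nakayama lemma,
$\Wc/\mathcal N_0=\C[\hbar]$. This algebra has no non-zero proper saturated ideal.
\end{proof}

Let $\widehat I$ be the closure of $R\cap I[\hbar]$ in $\widehat R$. It is stable
under $*$, under $Q$, under the grading and under $\{a,\cdot\}$ for every
$a\in\widehat R$. Define
\[
A=\Wc\big/\big((\widehat I\cap\Wc)+(\hbar-1)\Wc\big).
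\]
The ring $\widehat R/(\widehat I+\hbar\widehat R)$ has dimension $\dim\Oo=\dim\vv$. By
Lemma \ref{darboux}(a), it is a power series ring in $\dim\vv$ variables over
$\widehat\Wc/((\widehat I\cap\widehat\Wc)+\hbar\widehat\Wc)$. The latter is therefore
finite dimensional. Hence $A$ is a finite dimensional $*$-algebra. It inherits a
grading modulo $2$.

\subsection{\textbf{Positivity}}

\begin{proposition}\label{state}
The algebra $A$ has a non-zero $*$-representation on a Hilbert space.
\end{proposition}

\begin{proof}
Consider the cone of sums of elements $a^*a$ in the hermitian part of $A$. The
binomial series shows that $1$ is an interior point. If $-1$ is not in this cone,
then there is a non-zero linear form which is non-negative on it, and the
Gelfand--Naimark--Segal construction applies.

Suppose therefore that $1+\sum a_j^*a_j=0$ in $A$. Taking the even part, we may
assume that each $a_j$ is even or odd. Lift $a_j$ to a homogeneous element of $\Wc$
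of degree $d_j$. For $q$ large we obtain
\[
\hbar^q+\sum_j\hbar^{q-d_j}a_j^*a_j\in\widehat I.
\]
Hence for every $L$ there are $r_j\in R$ such that
\begin{equation}\label{squares}
\hbar^q+\sum_j\hbar^{q-d_j}r_j^*r_j\in(R\cap I[\hbar])+\mathcal F^{2L}.
\end{equation}

Choose a visible packet $v$ of width $0$ in $\Pi$, with center $\xi$ in a small
neighborhood of $E$. By Lemma \ref{symbol} and \L ojasiewicz's inequality, the
distance from $\xi$ to $\Ad(G)E$ is $O(t^{-\eta})$ for some $0<\eta\leq\frac12$.
Translating $v$ by a bounded sequence in $G$, we may assume that
$\xi=E+O(t^{-\eta})$.

Let $R$ act on $\Pi$ with $\hbar=1/t$. This action respects $*$, and $x_Z-B(E,Z)$
acts as $(it)^{-1}D_Z+O(t^{-\eta})$. So $rv=O(t^{-\eta L})$ for every
$r\in R\cap\mathcal F^{2L}$. Apply \eqref{squares} to $v$ and take the scalar product
with $v$. We find that $t^{-q}\|v\|^2=O(t^{-\eta L})$ for all $L$. This contradicts
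the visibility of $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $\overline A$ be the quotient of $A$ by the common kernel of its
$*$-representations. By Proposition \ref{state}, it is a non-zero finite dimensional
$C^*$-algebra. Its group of $*$-automorphisms is compact. Since $Q$ is connected and
semisimple without compact factors, it acts trivially on $\overline A$. Hence the
homogeneous elements of $\Wc$ which vanish in $\overline A$ span a proper saturated
ideal $\mathcal N$, containing both $\q\cdot\Wc$ and $\widehat I\cap\Wc$.

Now complete the Rees algebra of $\mathcal A$ at $E$. The completion
$\widehat{\mathcal A}$ has no $\hbar$-torsion, and modulo $\hbar$ it is the ring of
formal functions on $\Oo$ at $E$. The $y_Z$ give coordinates on this formal
neighborhood. So $\widehat{\mathcal A}$ is the formal Weyl algebra generated by their
images, and its center is $\C[[\hbar]]$. The natural map
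$\chi:\widehat R\to\widehat{\mathcal A}$ therefore sends $\Wc$ onto $\C[\hbar]$. It
preserves degrees and is $Q$-equivariant. By Lemma \ref{unique}, the kernel of
$\chi|_\Wc$ is $\mathcal N$.

It follows from Lemma \ref{darboux} that $\chi(\widehat I)=0$. The Rees algebra of
$\mathcal A$ embeds in $\widehat{\mathcal A}$, because $\Oo$ is irreducible. Thus
$I\subseteq I(\Oo)$. The ideal $I$ is prime, and the two quotients of $\U(\g_\C)$ have
the same Gelfand--Kirillov dimension, $\dim\Oo$. Hence $I=I(\Oo)$ by \cite{BK}. In
particular, $E$ determines the infinitesimal character of $\Pi$. The last assertion
follows from Harish-Chandra's finiteness theorem.
\end{proof}

\appendix

\section{\textbf{Packets and the wave front set of a character}}\label{appWF}

Here we prove Lemma \ref{compare}. A constant sequence is a packet with center $0$, so
we need only consider $E\neq0$. For $\chi\in C_c^\infty(\g)$ put
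\[
F_\chi(\zeta)=\int_\g\chi(Z)e^{-iB(\zeta,Z)}\sigma(\exp Z)\,dZ\qquad(\zeta\in\g).
\]

Suppose $E\notin\WP(\sigma)$. Choose a bounded neighborhood $\Omega$ of $E$ containing
the center of no visible packet of width $0$. By Lemma \ref{create}, the operators
\eqref{cutoff} with $\epsilon=0$ and $\xi\in\Omega$ have norm $O(t^{-\infty})$. This
is uniform for $\phi$ in a bounded set and $\kappa$ in a compact family, since
otherwise they would produce a visible packet.

Let $\chi$ have small support and let $\xi$ be close to $E$. Take
$\psi\in C_c^\infty(\g)$ with integral $1$, and insert
\[
1=t^{\dim\g/2}\int_\g\psi(t^{1/2}(Z-Z_0))\,dZ_0
\]
in the integral defining $F_\chi(t\xi)$. For fixed $Z_0$, write
$\exp Z=\exp Z_0\cdot\kappa_{Z_0}(\ell_{Z_0}(Z-Z_0))$. Here $\ell_{Z_0}$ is the left
trivialized differential of $\exp$ at $Z_0$, and $\kappa_{Z_0}$ is a chart as in
\eqref{cutoff}. The resulting piece is a bounded multiple of $\sigma(\exp Z_0)$ times
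an operator \eqref{cutoff}, whose center is the transpose of $\ell_{Z_0}^{-1}$ applied
to $\xi$. That center lies in $\Omega$. Hence $\|F_\chi(t\xi)\|=O(t^{-\infty})$,
uniformly for $\xi$ near $E$.

There is an element $\Delta$ of the enveloping algebra of $K$ such that
$\sigma(\Delta)$ has an inverse of trace class. Integration by parts expresses
$\sigma(\Delta)F_\chi(t\xi)$ as a combination of operators $F_{\chi'}(t\xi)$, with
coefficients polynomial in $t\xi$. Thus $\tr F_\chi(t\xi)=O(t^{-\infty})$, and
$E\notin\WF(\sigma)$.

Conversely, let $\sigma$ be irreducible and unitary, and let $E\notin\WF(\sigma)$. By
\cite[Theorems 1.4 and 1.8]{H1}, there is $\chi$, equal to $1$ near $0$, such that
$\|F_\chi(t\xi)\|=O(t^{-\infty})$ uniformly for $\xi$ near $E$. Form $T_\g$ with
$s=t^{3/4}$. For large $t$, Fourier inversion gives
\[
T_\g=s^{\dim\g}\int_\g\widehat\phi(\zeta)F_\chi(t\xi-s\zeta)\,d\zeta,
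\]
where $\widehat\phi$ is a Schwartz function. Since $F_\chi$ is bounded, the right-hand
side is $O(t^{-\infty})$ for $\xi$ in a smaller neighborhood of $E$. If $v$ is a
packet of width $0$ with such a center, then $v=T_\g v+O(t^{-L/4})$ by
\eqref{taylor}. As $L$ is arbitrary, $v$ is not visible.

\section{\textbf{A quantum Darboux lemma}}\label{appDarboux}

Here we prove Lemma \ref{darboux}. The bracket maps $\mathcal F^k\times\mathcal F^l$
to $\mathcal F^{k+l-2}$ and preserves hermitian elements. The graded algebra of the
filtration is the tensor product of the Weyl algebra of $\vv$ over $\C[\hbar]$ and
the symmetric algebra of $\z$.

Start with $y_Z=x_Z-B(E,Z)$. Suppose that the error
\[
\{y_Z,y_{Z'}\}-B(E,[Z,Z'])
\]
lies in $\mathcal F^k$, which initially holds with $k=1$. On Weyl symbols in the
graded algebra, the operators $\{y_Z,\cdot\}$ act as constant vector fields. By the
Jacobi identity, the class of the error in $\mathcal F^k/\mathcal F^{k+1}$ is a closed
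$2$-form in the variables $\vv$, with polynomial coefficients. The homotopy formula of
Poincar\'e's lemma gives a primitive $\vv\to\mathcal F^{k+1}/\mathcal F^{k+2}$. It is
hermitian, $Q$-equivariant and homogeneous. Lift it by symmetrization and subtract it
from $y$. The new error lies in $\mathcal F^{k+1}$. This process converges to the
required map.

Take a symplectic basis of $\vv$, and let $y_1,\dots,y_r$ be the corresponding
elements. Brackets with the dual basis define commuting derivations $\partial_j$ of
$\widehat R$ such that $\partial_jy_l=\delta_{jl}$. The series
\[
\pi_j(a)=\sum_{k\geq0}\frac{(-y_j)^k}{k!}\,\partial_j^ka
\]
converges, $\partial_j\pi_j=0$, and $a=\sum_ky_j^k\pi_j(\partial_j^ka)/k!$. Applying
this to each variable in turn proves (a).

For a weight vector $Z\in\z$, let $a_Z$ be the constant coefficient in the expansion of
$x_Z$. Since $B(E,Z)=0$ and $B(E,[\vv,Z])=0$, we have $a_Z\equiv x_Z\bmod\mathcal F^2$.
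The weights of $h$ on $\z$ are non-negative, so $a_Z$ is homogeneous of degree at least
$2$. By passing to the graded algebra, we see that the ordered monomials in $\hbar$ and
the $a_Z$, with $Z$ in a basis of $\z$, form a topological basis of $\widehat\Wc$.
Finally, $B(E,[\g,\z])=0$ implies that the differential of $\{a_Z,a_{Z'}\}$ at the
origin is $[Z,Z']$. This proves (b).

\begin{thebibliography}{BMSZ}

\bibitem[BMSZ]{BMSZ} D. Barbasch, J.-J. Ma, B. Sun and C.-B. Zhu, \emph{Special
unipotent representations of real classical groups: construction and unitarity},
arXiv:1712.05552.

\bibitem[BV]{BV} D. Barbasch and D. Vogan, \emph{The local structure of characters},
J. Funct. Anal. 37 (1980).

\bibitem[Be]{Be} J. Bernstein, \emph{$P$-invariant distributions on $GL(N)$ and the
classification of unitary representations of $GL(N)$ (non-Archimedean case)}, Lecture
Notes in Math. 1041, Springer, 1984.

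\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete
subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[BK]{BK} W. Borho and H. Kraft, \emph{\"Uber die Gelfand-Kirillov-Dimension},
Math. Ann. 220 (1976).

\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix
coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem[Fo]{Fo} G. Folland, \emph{Harmonic analysis in phase space}, Princeton Univ.
Press, 1989.

\bibitem[dG]{dG} W. de Graaf, \emph{Computations with nilpotent orbits in SLA},
preprint, 2013.

\bibitem[He]{He} H. He, \emph{Unitary representations and theta correspondence for type
I classical groups}, J. Funct. Anal. 199 (2003).

\bibitem[H1]{H1} R. Howe, \emph{Wave front sets of representations of Lie groups}, in:
Automorphic forms, representation theory and arithmetic (Bombay, 1979), Tata Institute,
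1981.

\bibitem[H2]{H2} R. Howe, \emph{On a notion of rank for unitary representations of the
classical groups}, in: Harmonic analysis and group representations, Liguori, 1982.

\bibitem[H3]{H3} R. Howe, \emph{Transcending classical invariant theory}, J. Amer.
Math. Soc. 2 (1989).

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the
classification of automorphic representations I}, Amer. J. Math. 103 (1981).

\bibitem[LMT]{LMT} E. Lapid, G. Mui\'c and M. Tadi\'c, \emph{On the generic unitary
dual of quasisplit classical groups}, Int. Math. Res. Not. (2004).

\bibitem[L1]{L1} J.-S. Li, \emph{Singular unitary representations of classical groups},
Invent. Math. 97 (1989).

\bibitem[L2]{L2} J.-S. Li, \emph{On the classification of irreducible low rank unitary
representations of classical groups}, Compositio Math. 71 (1989).

\bibitem[Lo1]{Lo1} I. Losev, \emph{Quantized symplectic actions and $W$-algebras},
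J. Amer. Math. Soc. 23 (2010).

\bibitem[Lo2]{Lo2} I. Losev, \emph{Finite-dimensional representations of $W$-algebras},
Duke Math. J. 159 (2011).

\bibitem[Lo3]{Lo3} I. Losev, \emph{Deformations of symplectic singularities and orbit
method for semisimple Lie algebras}, Selecta Math. 28 (2022).

\bibitem[LMM]{LMM} I. Losev, L. Mason-Brown and D. Matvieievskyi, \emph{Unipotent
ideals and Harish-Chandra bimodules}, arXiv:2108.03453.

\bibitem[LY]{LY} I. Losev and S. Yu, \emph{On Harish-Chandra modules over quantizations
of nilpotent orbits}, preprint, 2023.

\bibitem[MPP]{MPP} M. McKee, A. Pasquale and T. Przebinda, \emph{The wave front set
correspondence for dual pairs with one member compact}, arXiv:2108.10545.

\bibitem[NV]{NV} P. Nelson and A. Venkatesh, \emph{The orbit method and analysis of
automorphic forms}, Acta Math. 226 (2021).

\bibitem[NZ]{NZ} S. Nonnenmacher and M. Zworski, \emph{Decay of correlations for
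normally hyperbolic trapping}, Invent. Math. 200 (2015).

\bibitem[Oh]{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of
unitary representations and applications to Kazhdan constants}, Duke Math. J. 113
(2002).

\bibitem[P1]{P1} T. Przebinda, \emph{Characters, dual pairs, and unitary
representations}, Duke Math. J. 69 (1993).

\bibitem[P2]{P2} T. Przebinda, \emph{The character and the wave front set
correspondence in the stable range}, arXiv:1602.08401.

\bibitem[Sa]{Sa} H. Salmasian, \emph{Isolatedness of the minimal representation and
minimal decay of exceptional groups}, Manuscripta Math. 120 (2006).

\bibitem[Vo]{Vo} D. Vogan, \emph{The orbit method and primitive ideals for semisimple
Lie algebras}, in: Lie algebras and related topics, CMS Conf. Proc. 5, 1986.

\bibitem[Wa]{Wa} N. Wallach, \emph{Real reductive groups I, II}, Academic Press, 1988
and 1992.

\bibitem[Ya]{Ya} O. Yakimova, \emph{On the derived algebra of a centraliser}, Bull.
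Sci. Math. 134 (2010).

\bibitem[Zh]{Zh} C.-B. Zhu, \emph{Local theta correspondence and nilpotent invariants},
arXiv:1802.01774.

\end{thebibliography}
\end{document}
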